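\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Sph}{\mathscr S}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\Gt}{\widetilde G}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}

\title{On centres of convex subsets of spherical buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a closed, convex subset of a thick spherical building.
The strong form of Tits's Centre Conjecture predicts that either $C$ is a
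subbuilding, or its stabilizer fixes a point of $C$.
We prove this whenever $C$ contains a single simplex of its own dimension.
There is no restriction on the type, the rank, or the acting group, and
$C$ need not be a subcomplex.
In particular, we obtain a short proof of the Centre Conjecture for
subcomplexes, including type $\mathsf E_8$.
We also show that, in simply laced type, a convex chamber subcomplex is a
subbuilding or has circumradius at most $\pi/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\Sph$ is a spherical building with its CAT(1) metric, and
$C$ is a closed, convex subset of $\Sph$.
For the purposes of this introduction, $\Sph$ is thick; the main example is the
building $\Sph(\Gt)$ of a reductive group $\Gt$ over a field \cite{CLT}.
Following Serre \cite{Serre}, we call $C$ \emph{completely reducible}, or a
subbuilding, if each of its points has an opposite in $C$.

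Suppose that a finite group $\Gamma$ acts on $\Gt$, and let $G$ be the smooth,
connected fixed-point group.
Prasad and Yu \cite{PY}, and under weaker hypotheses Adler, Lansky, and Spice
\cite{ALS}, identify $\Sph(\Gt)^\Gamma$ with $\Sph(G)$.
To descend a $\Gamma$-stable configuration from $\Gt$ to $G$, one must also know
that it contains a fixed point.
The \emph{strong Centre Conjecture} \cite[\S2]{BMR} predicts that this is so for
convex configurations, with the evident exception: if $C$ is not completely
reducible, then it has a \emph{centre}, that is, a point fixed by all
automorphisms of $\Sph$ that preserve $C$.

There are two general situations in which the conjecture is known.
The first is that $C$ is a subcomplex.
This is Tits's Centre Conjecture, which was proved type by type, by
M\"uhlherr and Tits \cite{MT} for the classical types,
by Leeb and Ramos-Cuevas \cite{LR} for $\mathsf F_4$ and $\mathsf E_6$, and
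by Ramos-Cuevas \cite{RC1} for $\mathsf E_7$ and $\mathsf E_8$.
M\"uhlherr and Weiss \cite{MW} gave another proof for chamber subcomplexes.
The second is that $C$ has dimension at most $2$, which is due to Balser and
Lytchak \cite{BL}.
Particular convex sets arising in invariant theory are treated in
\cite{Kempf,Rousseau,BMR}.
As is pointed out in \cite[\S2]{BMR}, the proofs for subcomplexes depend on the
simplicial structure of $C$, and it is not clear how to do without it.

We prove three related results.
Theorem \ref{thm:centre}, the main one, shows that one simplex is enough:
the conjecture holds as soon as $C$ contains a simplex of the same dimension as
$C$, whatever the shape of the rest of $C$.
For example, it holds for every closed, convex set that contains a chamber.
Theorem \ref{thm:root} produces a centre in an arbitrary closed, convex set from
a single point of root type that has no opposite there.
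Theorem \ref{thm:radius} concerns the sharper question of Kleiner and Leeb
\cite[Question 1.5]{KL}, whether a convex set that is not a subbuilding lies in a
ball of radius $\pi/2$.
Ramos-Cuevas \cite{RC2} answered it affirmatively for subcomplexes in type
$\mathsf A_n$, and for chamber subcomplexes in type $\mathsf D_n$.
We do so for chamber subcomplexes in all simply laced types at once, which adds
$\mathsf E_6$, $\mathsf E_7$, and $\mathsf E_8$.

We do not prove the strong conjecture in full.
For convex sets that contain no simplex of their own dimension, our only result
is Theorem \ref{thm:root}.

Theorem \ref{thm:centre} contains the results of \cite{MT,LR,RC1} on the Centre
Conjecture, and its proof does not use them.
Apart from standard facts about buildings and root systems, we quote only the
theorem of Balser and Lytchak.
The idea is to treat the points of root type that have no opposite in $C$ as
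though they were nilpotent elements of a Lie algebra.
They are closed under an operation that imitates the bracket, and we prove an
analogue of Engel's theorem, which places them in an open hemisphere.
So, if there is no centre, then every point of root type in $C$ has an opposite
in $C$.
One simplex then supplies enough such points to build a whole sphere.

Several ingredients have precedents.
Points of root type are central to \cite{LR,RC1}, and also to \cite{MW}, where
they are studied through root groups and results of Timmesfeld.
Proposition \ref{prop:Engel} is modelled on Jacobson's version of Engel's theorem
for weakly closed sets \cite[Ch.~II]{Jacobson}.
Lemma \ref{lem:Kostant} is essentially due to Kostant \cite{Kostant1}, and
Proposition \ref{prop:cascade} follows his cascade of roots \cite{Kostant2}.
Lemma \ref{lem:optimal}(c) is the argument of Kempf and Rousseau.
The use of the distance to the boundary in \S\ref{sec:radius} follows \cite{RC2}.

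Notation is set up in \S\ref{sec:notation}, and the theorems are stated in
\S\ref{sec:main}.
After some elementary lemmas in \S\ref{sec:generalities}, we prove the Engel
theorem and Theorem \ref{thm:root} in \S\ref{sec:Engel}.
When $C$ contains no chamber, roots have to be replaced by their projections to
an intersection of walls.
These are studied in \S\ref{sec:projected}, where the exceptional types come down
to a table with ten rows.
Theorems \ref{thm:centre} and \ref{thm:radius} are proved in
\S\ref{sec:centre} and \S\ref{sec:radius}.

\section{Notation and recollections}
\label{sec:notation}

\subsection*{Buildings}
Let $W$ be a finite reflection group on a Euclidean space $\A$; it may have
nonzero fixed vectors.
Let $\Sph$ be a spherical building, not necessarily thick, modelled on $(\A,W)$.
We work in the Euclidean cone $V$ over $\Sph$.
This is a complete CAT(0) space, with distance function $d$ and apex $0$.
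See \cite{AB,BH} for the facts recalled here.

Each apartment $A$ of $V$ is a Euclidean vector space, with a family of
\emph{charts} $A\to\A$ permuted simply transitively by $W$.
The walls cut $A$ into cones, whose closures we call \emph{facets}.
Facets of codimension $0$ and $1$ are \emph{chambers} and \emph{panels}.
Any two facets lie in an apartment.
So do a half-apartment and any chamber having a panel in its boundary wall.
Every chamber has an opposite in every apartment.
An \emph{automorphism} of $V$ is an isometry that fixes $0$ and permutes the
apartments and the facets.
It need not preserve types.

For $x,y\in V$, we compute $x+y$, $\pair xy$, and $|x|$ in any apartment
containing $x$ and $y$.
The results do not depend on the apartment.
Addition is commutative, but is in general not associative.

If $c$ is a chamber in an apartment $A$, then the retraction
$\rho=\rho_{A,c}\colon V\to A$ is $1$-Lipschitz, and restricts to a
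chart-preserving isometry on every apartment that contains $c$.
Thus $\pair{\rho x}{\rho y}\ge\pair xy$, with equality if $x\in c$.
Taking $A$ to contain $x$ and $y$, and $c$ to contain $x+y$, we get
\begin{equation}
\label{eq:super}
\pair z{x+y}\ge\pair zx+\pair zy
\qquad\text{for all $x,y,z\in V$.}
\end{equation}

When $W$ is the Weyl group of a reduced root system $\Phi\subset\A$, a
\emph{root vector} is a point of $V$ that some chart carries into $\Phi$.
In simply laced type, we normalize all roots to have squared length $2$.

\subsection*{Convex cones}
A \emph{convex cone} is a nonempty subset of $V$ that is stable under addition
and under multiplication by nonnegative scalars.
Intersection with the unit sphere $\Sph$ identifies closed, convex cones with
closed, convex subsets of $\Sph$.
From now on, we use cones.
The \emph{dimension} of a convex cone $C$ is the largest dimension of $C\cap A$,
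as $A$ ranges over the apartments.
It exceeds the dimension of $C\cap\Sph$ by one.

\begin{defn}
Let $C$ be a closed, convex cone.
A point $x\in C$ is \emph{opposed} (in $C$) if $x+x'=0$ for some $x'\in C$, and
\emph{unopposed} otherwise.
The cone is \emph{completely reducible} if all its points are opposed.
A \emph{centre} of $C$ is a nonzero point of $C$ that is fixed by every
automorphism of $V$ preserving $C$.
\end{defn}

In these terms, \cite[Theorem 1.1]{BL} gives the following.

\begin{prop}[Balser--Lytchak]
\label{prop:BL}
A closed, convex cone of dimension at most $3$ is completely reducible or has a
centre.
\end{prop}

\section{Statements of the main theorems}
\label{sec:main}

\begin{notation}
\label{notn:main}
Let $V$ be the cone over a spherical building modelled on $(\A,W)$, and let $C$
be a closed, convex cone in $V$.
\end{notation}

\begin{mainthm}
\label{thm:centre}
Suppose that $W$ has no factor of type $\mathsf H_4$, as is the case whenever the
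building is thick.
If $C$ contains a facet of dimension $\dim C$, then $C$ is completely reducible
or has a centre.
\end{mainthm}

\begin{mainthm}
\label{thm:root}
Suppose that $W$ is the Weyl group of a reduced root system $\Phi$.
\begin{enumerate}[label=(\arabic*)]
\item
Let $\U$ be a set of root vectors such that $\xi+\eta\in\U$ whenever
$\xi,\eta\in\U$ and $\pair\xi\eta<0$.
Then there is $z\in V$ with $\pair z\xi>0$ for all $\xi\in\U$.
\item
If $C$ contains an unopposed root vector, then $C$ has a centre.
\end{enumerate}
\end{mainthm}

\begin{mainthm}
\label{thm:radius}
Suppose that $W$ is simply laced, and that $C$ is a union of chambers.
Then $C$ is completely reducible, or has a centre $z$ such that
$\pair zx\ge0$ for all $x\in C$.
\end{mainthm}

Every convex subcomplex satisfies the hypothesis on $C$ in
Theorem \ref{thm:centre}.
So does the closed, convex hull of any set that contains a chamber.
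Such a hull need not be a subcomplex, even if the set is a union of chambers.

\begin{example}
View an apartment of type $\mathsf A_8$ as the space of real $3\times3$ arrays,
modulo constants.
Ordering the entries by rows, and by columns, gives two chambers.
The smallest convex subcomplex containing both is the cone of arrays that weakly
decrease in both directions.
The indicator function of the upper-left $2\times2$ block spans an extreme ray of
this cone, and lies in neither chamber.
So it is not in the convex hull of the two chambers.
\end{example}

If $\Gamma$ is finite and preserves a Borel--torus pair, or has order invertible
in the ground field, then $\Sph(\Gt)^\Gamma=\Sph(G)$ by \cite[\S3]{ALS} and
\cite{PY}.
Choosing a $\Gamma$-invariant metric, we get the following consequence of
Theorem \ref{thm:centre}.

\begin{cor}
Let a finite group $\Gamma$ act on a connected, reductive group $\Gt$ in one of
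these two ways.
A $\Gamma$-stable, closed, convex subset of $\Sph(\Gt)$ that contains a facet of
its own dimension is completely reducible, or meets $\Sph(G)$.
\end{cor}

\section{Generalities}
\label{sec:generalities}

We keep Notation \ref{notn:main} for the rest of the paper, and put $r=\dim C$.

\subsection*{Optimal points}

\begin{lem}
\label{lem:optimal}\hfill
\begin{enumerate}[label=(\alph*)]
\item
If $x'$ is the point of $C$ nearest to $x\in V$, then $|x'|\le|x|$, and
$\pair{x'}y\ge\pair xy$ for all $y\in C$.
\item
A chain of nonempty, closed, convex subsets of a ball in $V$ has nonempty
intersection.
\item
Let $f\colon C\to\R$ be continuous, positively homogeneous, superadditive, and
somewhere positive.
Then $\{f\ge1\}$ has a unique shortest element $z$, and
$\pair zy\ge|z|^2f(y)$ for all $y\in C$.
If $f$ is invariant under the stabilizer of $C$, then $z$ is a centre.
\end{enumerate}
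\end{lem}

\begin{proof}
In a complete CAT(0) space, nearest-point projection to a nonempty, closed,
convex set is well defined and $1$-Lipschitz \cite[II.2.4]{BH}.

(a) The projection fixes $0$, so $|x'|\le|x|$.
For $t>0$, \eqref{eq:super} gives
\[
0\le d(x,x'+ty)^2-d(x,x')^2\le2t\bigl(\pair{x'}y-\pair xy\bigr)+t^2|y|^2.
\]
Divide by $t$, and let $t$ tend to $0$.

(b) If $z$ and $z'$ are the shortest elements of two members of the chain, the
second contained in the first, then $d(z,z')^2\le|z'|^2-|z|^2$.
So the shortest elements form a Cauchy net, whose limit lies in every member.

(c) The set $\{f\ge1\}$ is nonempty, closed, and convex, and omits $0$.
For small $t>0$, we have $f(z+ty)\ge1+tf(y)>0$, hence
$|z+ty|\ge(1+tf(y))|z|$.
Now differentiate at $t=0$.
The last assertion follows from uniqueness.
\end{proof}

\subsection*{Opposed points}

\begin{lem}
\label{lem:ideal}
If $x,y\in C$ and $x+y$ is opposed, then $x$ is opposed.
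\end{lem}

\begin{proof}
Put $u=x+y$.
For small $\epsilon>0$, the points $u$ and $u+\epsilon y$ lie in a common
chamber, and $(1+\epsilon)u=\epsilon x+(u+\epsilon y)$.
Replacing $(x,y)$ by $(\epsilon x,u+\epsilon y)$, we may therefore assume that
$y$ and $u$ lie in a common chamber.
Choose $u'\in C$ with $u+u'=0$, and an apartment containing that chamber and
$u'$.
In this apartment, the point $v=y+u'$ of $C$ equals $y-u$.
Thus $|v|=d(y,u)=|x|$, and \eqref{eq:super} gives
\[
\pair vx\le\pair vu-\pair vy=-|v|^2.
\]
Hence $x+v=0$.
\end{proof}

\begin{cor}
\label{cor:criterion}
Let $\tau\subset C$ be a facet of dimension $r$.
If some point $p$ in the relative interior of $\tau$ is opposed, then $C$ is
completely reducible.
\end{cor}

\begin{proof}
Given $x\in C$, choose an apartment containing $\tau$ and $x$.
Since $\dim C=r$, the point $x$ lies in the span of $\tau$ there.
So $p-\epsilon x\in\tau$ for small $\epsilon>0$, and
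Lemma \ref{lem:ideal} applies to $p=\epsilon x+(p-\epsilon x)$.
\end{proof}

\subsection*{Full apartments}
Call an apartment or a chamber \emph{full} if it meets $C$ in a set of dimension
$r$.
For a full apartment $A$, write $E_A$ for the span of $C\cap A$.
It is also the span of $C\cap c$, for any full chamber $c$ of $A$.

Let $x\in C$.
An apartment $A$ that contains $x$ and a full chamber is full.
If $A$ is any full apartment containing $x$, then every neighbourhood of $x$ in
$C\cap A$ has dimension $r$, so $x$ lies in a full chamber of $A$.
In particular, any two points of $C$ lie in a full apartment.

Suppose that $x$ lies in two full apartments $A$ and $A'$.
Choose full chambers $c\subset A$ and $c'\subset A'$ containing $x$, and an
apartment $A''$ containing both.
The retractions $\rho_{A,c}$ and $\rho_{A',c'}$ give chart-preserving isometries
from $A''$ to $A$ and $A'$.
They fix $x$, and carry $E_{A''}$ to $E_A$ and $E_{A'}$.
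This justifies the following definition.

\begin{defn}
\label{defn:position}
Fix a subspace $E\subset\A$ such that every full apartment $A$ has a chart
carrying $E_A$ to $E$.
Let $N$ be the group of isometries of $E$ induced by its stabilizer in $W$.
The image of $x\in C\cap A$ under such a chart is well defined up to $N$,
independently of $A$ and of the chart.
We call it the \emph{position} of $x$.
\end{defn}

A retraction $\rho_{A,c}$ with $c$ full carries $C$ into $E_A$, and preserves
positions.
If $C$ contains a facet of dimension $r$, then $E$ is an intersection of walls.

\begin{lem}
\label{lem:crossing}
Let $c_1$ and $c_2$ be full chambers of an apartment $A$, and suppose that
$c_1\cap c_2$ contains a spanning subset of a hyperplane $H$ of $E_A$.
Identify $E_A$ with $E$ by a chart.
For $\xi\in C$, either $\rho_{A,c_1}\xi=\rho_{A,c_2}\xi$, or the reflection $s$
of $E$ in $H$ belongs to $N$ and $\rho_{A,c_1}\xi=s\rho_{A,c_2}\xi$.
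\end{lem}

\begin{proof}
Put $\rho_i=\rho_{A,c_i}$, and let $e$ be a full chamber containing $\xi$.
There is $w\in W$ such that $\rho_1=w\rho_2$ on $e$.
Both $\rho_1(C\cap e)$ and $\rho_2(C\cap e)$ span $E$, so $w$ preserves $E$.
For $x\in c_1\cap c_2$ and $y\in e$, we have
$\pair x{w\rho_2y}=\pair xy=\pair x{\rho_2y}$.
Since $\rho_2(e)$ spans $A$, it follows that $w$ fixes $x$.
Thus $w$ fixes $H$ pointwise.
\end{proof}

\section{An Engel theorem for buildings}
\label{sec:Engel}

In this section, we assume that $E$ is an intersection of walls (possibly all of
$\A$).

\begin{defn}
\label{defn:rigid}
A finite, $N$-stable subset $R$ of $E\smallsetminus\{0\}$ is \emph{rigid} if it
has the following property.
Whenever $a,b\in R$ satisfy $\pair ab<0$ and $a+b\in R$, there is no reflection
$s\in N$ such that
\[
\pair ab<\pair{sa}b<0.
\]
\end{defn}

Informally, folding an obtuse angle of this kind cannot make it smaller and still
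leave it obtuse.

\begin{prop}
\label{prop:Engel}
Let $R$ be rigid.
Let $\U$ be a set of points of $C$ with positions in $R$, such that
$\xi+\eta\in\U$ whenever $\xi,\eta\in\U$ and $\pair\xi\eta<0$.
Then there is $z\in C$ with $\pair z\xi\ge1$ for all $\xi\in\U$.
\end{prop}

\begin{proof}
Call a subset $\M$ of $\U$ \emph{positive} if some $z\in V$ satisfies
$\pair z\xi>0$ for all $\xi\in\M$.

\emph{Step 1: there is a maximal positive subset.}
Suppose that $z$ witnesses the positivity of $\M$, and let $c$ be a chamber
containing $z$.
After a retraction centred at $c$, and a chart carrying $c$ to a fixed chamber of
$\A$, the set $\M$ becomes a subset of the finite set $WR$.
So the conditions $\pair x\xi\ge1$, for $\xi\in\M$, on a point $x\in c$ form one
of finitely many solvable systems of linear inequalities.
They therefore have a solution of length at most $K$, where $K$ depends only on
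$R$.
By Lemma \ref{lem:optimal}(a), the set
\[
Z(\M)=\{z\in C\mid |z|\le K\text{ and }\pair z\xi\ge1\text{ for all }\xi\in\M\}
\]
is nonempty.
It is closed, and convex by \eqref{eq:super}.
By Lemma \ref{lem:optimal}(b), the union of a chain of positive subsets is
positive.
So there is a maximal one, say $\M$.
It suffices to show that $\M=\U$.
Suppose not.

\emph{Step 2: the choice of $z$ and $\eta$.}
Let $\mathcal H$ be the set of hyperplanes of $E$ cut out by walls.
Choose a point of $Z(\M)$ and a full chamber $c$ containing it.
Perturbing the point within $C\cap c$, we find $z$ in the relative interior of
$C\cap c$ such that $\pair z\xi>0$ for all $\xi\in\M$, and such that the position
of $z$ lies in none of the finitely many proper subspaces
\[
H\quad\text{and}\quad(H\cap H')+\R b
\qquad(H,H'\in\mathcal H,\ H\ne H',\ b\in R).
\]
By maximality, $\M$ is the set of all $\xi\in\U$ with $\pair z\xi>0$.
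The function $\pair z\cdot$ takes finitely many values on $\U$, so we may choose
$\eta\in\U\smallsetminus\M$ to maximize it on $\U\smallsetminus\M$.
If $\xi\in\M$, then $\pair z{\xi+\eta}>\pair z\eta$ by \eqref{eq:super}.
Hence
\begin{equation}
\label{eq:normalize}
\xi\in\M\text{ and }\pair\xi\eta<0
\quad\Longrightarrow\quad
\xi+\eta\in\M.
\end{equation}

Choose an apartment $A$ containing $c$ and $\eta$, and identify $E_A$ with $E$.
Put $z_t=z+t\eta$ for $t\ge0$.
This ray stays in the relative interior of $C\cap A$, and crosses the members of
$\mathcal H$ one at a time.
Let $c_0,\dots,c_m$ be chambers of $A$ containing the successive components of
$E\smallsetminus\bigcup\mathcal H$ that it meets.
They are full, Lemma \ref{lem:crossing} applies to consecutive ones, and $c_m$
contains $\eta$.

\emph{Step 3: the slopes along the ray.}
For $\xi\in\M$, put $\phi_\xi(t)=\pair{z_t}\xi$ and $a_i=\rho_{A,c_i}\xi\in R$.
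While $z_t$ is in $c_i$, we have $\phi_\xi(t)=\pair{z_t}{a_i}$.
In particular, there are only finitely many distinct functions $\phi_\xi$.
Each is concave, by \eqref{eq:super}, so its slopes satisfy
\[
\pair{a_0}\eta\ge\dots\ge\pair{a_m}\eta=\pair\xi\eta.
\]
We claim that
\begin{equation}
\label{eq:flat}
\pair{a_i}\eta<0
\quad\Longrightarrow\quad
\pair{a_i}\eta=\pair\xi\eta\text{ and }\rho_{A,c_i}(\xi+\eta)=a_i+\eta.
\end{equation}
The first conclusion implies the second, because a $1$-Lipschitz map that
preserves the distance between two points carries their midpoint to the midpoint
of their images.
We prove the first by descending induction on $i$.
It is clear for $i=m$.
If $i<m$ and $\pair{a_i}\eta<0$, then $\pair{a_{i+1}}\eta<0$, so both conclusions
hold for $i+1$.
Since $\xi+\eta\in\U$, we get $a_{i+1}+\eta\in R$.
By Lemma \ref{lem:crossing}, $a_i$ is $a_{i+1}$ or its image under a reflection
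in $N$.
Rigidity now gives $\pair{a_i}\eta=\pair{a_{i+1}}\eta$, as required.

\emph{Step 4: enlarging $\M$.}
Let $t_0\ge0$ be the solution of $\pair{z_{t_0}}\eta=0$.
We claim that $\phi_\xi$ is positive on $[0,t_0]$ for every $\xi\in\M$.
If not, let $t_1\in(0,t_0]$ be the first time at which one of these functions
vanishes.
Among those $\xi\in\M$ with $\phi_\xi(t_1)=0$, choose one for which
$\pair\xi\eta$ is largest.
The slope of $\phi_\xi$ just before $t_1$ is negative.
By \eqref{eq:flat} and \eqref{eq:normalize}, we have $\xi+\eta\in\M$, and
\[
\phi_{\xi+\eta}(t_1)=\phi_\xi(t_1)+\pair{z_{t_1}}\eta\le0.
\]
By the choice of $t_1$, the left side is $0$.
Since $\pair{\xi+\eta}\eta>\pair\xi\eta$, this contradicts the choice of $\xi$,
and proves the claim.

For $t$ slightly larger than $t_0$, the point $z_t$ now witnesses that
$\M\cup\{\eta\}$ is positive.
This contradicts the maximality of $\M$.
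\end{proof}

\begin{cor}
\label{cor:Engel}
In the situation of Proposition \ref{prop:Engel}, suppose that $\U$ is nonempty,
and that the stabilizer of $C$ permutes the rays through the points of $\U$.
Then $C$ has a centre.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:optimal}(c) to $f(x)=\inf_{\xi\in\U}\pair x\xi/|\xi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:root}]
For the convex cone $V$ itself, we have $E=\A$ and $N=W$.
The set $\Phi$ is rigid.
Indeed, an obtuse angle between two non-proportional roots is determined by the
ratio of their lengths.
So (1) follows from Proposition \ref{prop:Engel}.

For (2), let $\U$ be the set of unopposed root vectors in $C$.
If $\xi,\eta\in\U$ and $\pair\xi\eta<0$, then $\xi+\eta$ is nonzero, so it is a
root vector, and it is unopposed by Lemma \ref{lem:ideal}.
By (1) and Lemma \ref{lem:optimal}(a), the function
$f(x)=\inf_{\xi\in\U}\pair x\xi/|\xi|$ is positive somewhere on $C$.
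Automorphisms permute the walls, hence the rays through root vectors, so $f$ is
invariant under the stabilizer of $C$.
Now apply Lemma \ref{lem:optimal}(c).
\end{proof}

\section{Projected roots}
\label{sec:projected}

In this section, $W$ is the Weyl group of an irreducible, reduced root system
$\Phi$ spanning $\A$, and $E$ is an intersection of walls.
Write $\bar\alpha$ for the orthogonal projection of $\alpha$ to $E$.
Put $\Phi_0=\Phi\cap E^\perp$ and
$\bar\Phi=\{\bar\alpha\mid\alpha\in\Phi\smallsetminus\Phi_0\}$.

\begin{lem}
\label{lem:Kostant}
Let $a,b\in\bar\Phi$, with $\pair ab<0$ and $a+b\ne0$.
Then there are roots $\alpha$ and $\beta$ projecting to $a$ and $b$ such that
$\alpha+\beta$ is a root.
In particular, $a+b\in\bar\Phi$.
If $\Phi$ is simply laced, then $\pair ab\ge-1$.
\end{lem}

\begin{proof}
Start with any roots $\alpha$ and $\beta$ projecting to $a$ and $b$.
The Weyl group of $\Phi_0$ has fixed space $E$, so $\pair ab$ is the average of
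$\pair\alpha{w\beta}$ as $w$ ranges over this group.
No $w\beta$ equals $-\alpha$, and some $\pair\alpha{w\beta}$ is negative.
All the assertions follow.
\end{proof}

\begin{lem}
\label{lem:A}
If $\Phi$ has type $\mathsf A_n$, then $\bar\Phi$ is rigid.
\end{lem}

\begin{proof}
The space $E$ consists of the vectors in $\R^{n+1}$ that have sum $0$ and are
constant on the blocks of some partition.
Let $f_i$ be the average of the basis vectors in the $i$th block.
The $f_i$ are pairwise orthogonal, $\bar\Phi$ consists of their differences, and
a reflection $s\in N$ transposes two of them.
The condition in Definition \ref{defn:rigid} is symmetric in $a$ and $b$, so we
may assume that $a=f_1-f_2$ and $b=f_2-f_3$.
If $s$ fixes $f_2$, then
$\pair{sa}b=-|f_2|^2-\pair{sf_1}{f_3}\le\pair ab$.
If $s$ transposes $f_2$ and $f_j$, then $sf_1\in\{f_1,f_2\}$, and
$\pair{sa}b=\pair{sf_1}{f_2}+\pair{f_j}{f_3}\ge0$.
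\end{proof}

In the exceptional types, $\bar\Phi$ need not be rigid, but it can be exhausted
by rigid pieces.

\begin{prop}
\label{prop:E}
Suppose that $\Phi$ has type $\mathsf E_6$, $\mathsf E_7$, or $\mathsf E_8$, and
that $\dim E\ge4$.
Then $\bar\Phi$ has a partition into rigid sets $R_1,\dots,R_{11}$, some possibly
empty, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item
The index $i$ for which $a\in R_i$ depends only on $|a|$.
\item
If $a,b\in R_i$ and $\pair ab<0$, then $a+b\in R_1\cup\dots\cup R_i\cup\{0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
The system $\Phi_0$ spans $E^\perp$, and has rank at most $4$.
Let $P$ and $Q$ be its weight and root lattices.
For $\alpha\in\Phi\smallsetminus\Phi_0$, put $\alpha'=\alpha-\bar\alpha\in P$, and
\[
q(\bar\alpha)=2-|\bar\alpha|^2=|\alpha'|^2<2.
\]
The pairing of $\alpha'$ with each root of $\Phi_0$ lies in $\{0,\pm1\}$.
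So its component along each irreducible factor of $\Phi_0$ is zero or minuscule.
We call the set of factors where it is nonzero the \emph{support} of $\alpha'$.
Thus $q(\bar\alpha)$ is determined by the class of $\alpha'$ in $P/Q$.
It is the sum of the following contributions from the factors \cite{Bourbaki}:
\[
\begin{array}{c|ccccc}
\text{factor}&\mathsf A_1&\mathsf A_2&\mathsf A_3&\mathsf A_4&\mathsf D_4\\ \hline
P/Q&\Z/2&\Z/3&\Z/4&\Z/5&(\Z/2)^2\\
\text{nonzero classes}&\frac12&\frac23,\frac23&\frac34,1,\frac34&
\frac45,\frac65,\frac65,\frac45&1,1,1
\end{array}
\]

Suppose that $q(a)=q(b)=q$, $\pair ab<0$, and $a+b\ne0$.
By Lemma \ref{lem:Kostant}, we can compute $q(a+b)$ by adding two classes in
$P/Q$.
Also $0<|a+b|^2<2|a|^2$, so that
\begin{equation}
\label{eq:range}
2q-2<q(a+b)<2.
\end{equation}
The following table lists all possible values of $q$ other than $4/5$ and $6/5$.
Its fourth column comes from adding classes, and its last column from imposing
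\eqref{eq:range}.
\[
\begin{array}{c|c|l|l|l}
i&q&\text{support}&\text{value on a sum of classes}&q(a+b)\\ \hline
1&0&\text{empty}&0&0\\
2&1&2\mathsf A_1,\ \mathsf A_3,\text{ or }\mathsf D_4&0,\ 1,\ 2&1\\
3&4/3&2\mathsf A_2&0,\ 2/3,\ 4/3&4/3\\
4&3/2&3\mathsf A_1\text{ or }\mathsf A_3+\mathsf A_1&0,\ 1&\text{none}\\
5&5/3&\mathsf A_2+2\mathsf A_1&0,\ 2/3&\text{none}\\
6&1/2&\mathsf A_1&0,\ 1&0,\ 1\\
7&3/4&\mathsf A_3&0,\ 1&0,\ 1\\
8&5/4&\mathsf A_3+\mathsf A_1&0,\ 1&1\\
9&2/3&\mathsf A_2&0,\ 2/3,\ 4/3&0,\ 2/3,\ 4/3\\
10&7/6&\mathsf A_2+\mathsf A_1&0,\ 2/3,\ 1,\ 5/3&2/3,\ 1,\ 5/3
\end{array}
\]
In rows $2$ and $4$, only one type of support can occur for a given $\Phi_0$,
since its rank is at most $4$.
For $i\le10$, let $R_i$ consist of the elements of $\bar\Phi$ on which $q$ takes
the value in row $i$.
Let $R_{11}$ consist of those on which it is $4/5$ or $6/5$.
Then (a) and (b) hold, and it remains to check rigidity.

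For $i\le3$, any two non-opposite elements of $R_i$ that make an obtuse angle
have their sum in $R_i$.
The angle is therefore always $2\pi/3$, and $R_i$ is rigid.
For $i\in\{4,5,6,7,8,10\}$, no such sum lies in $R_i$, so there is nothing to
check.

Now take $i=9$.
Since $\pair{\bar\alpha}{\bar\beta}=\pair\alpha\beta-\pair{\alpha'}{\beta'}$,
inner products between elements of $R_9$ lie in $\frac13\Z$, and are integers
exactly when the supports differ.
Suppose that $a$, $b$, and $s$ violate rigidity.
Then $\pair ab=-2/3$ and $\pair{sa}b=-1/3$, so $a$, $b$, and $sa$ all have the
same support.
For any reflection $s$, we have
\[
\bigl(\pair ab-\pair{sa}b\bigr)^2
=\bigl(|a|^2-\pair a{sa}\bigr)\bigl(|b|^2-\pair b{sb}\bigr).
\]
The left side is $1/9$, so both factors on the right are $1/3$.
Thus $\pair a{sa}=1$, and $a$ and $sa$ have different supports.
This is a contradiction.

Finally, if $R_{11}$ is nonempty, then $\Phi_0$ has type $\mathsf A_4$, and
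$\Phi$ has type $\mathsf E_8$.
The roots in $E$ form a second system of type $\mathsf A_4$, which spans $E$ and
is preserved by $N$.
Every reflection in its automorphism group $\{\pm1\}\times S_5$ is the reflection
$s$ in one of its roots, say $\gamma$.
So $\pair ab-\pair{sa}b=\pair a\gamma\pair b\gamma$ is an integer.
Since $\pair ab\ge-1$ by Lemma \ref{lem:Kostant}, the set $R_{11}$ is rigid.
\end{proof}

\section{Proof of Theorem \ref{thm:centre}}
\label{sec:centre}

In this section, $C$ contains a facet $\tau$ of dimension $r$.
Proposition \ref{prop:cascade} is the point at which we use all of $\tau$, and
not just its span.

\begin{prop}
\label{prop:cascade}
Suppose that $W$ is the Weyl group of an irreducible, reduced root system $\Phi$
spanning $\A$.
If every point of $C$ with position in $\bar\Phi$ is opposed, then $C$ is
completely reducible.
If $\Phi$ has type $\mathsf C_n$, then it is enough to assume this for
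projections of long roots.
\end{prop}

\begin{proof}
Let $c$ be a chamber containing $\tau$, with set of simple roots $\Pi$, and let
$I\subset\Pi$ consist of those that vanish on $\tau$.
For $p\in\tau$, let $J(p)$ be the set of roots in $\Pi\smallsetminus I$ that
vanish at $p$.
The point $0$ is opposed.
We show that, if $p\in\tau$ is opposed and $J=J(p)$ is nonempty, then there is an
opposed $p_1\in\tau$ with $J(p_1)\subsetneq J$.
The result will then follow from Corollary \ref{cor:criterion}.

Choose an apartment $A$ containing $c$ and a point of $C$ opposite to $p$.
Then $C\cap A$ contains $-p$, and $E_A$ is the span of $\tau$.
In the root system with basis $I\cup J$, choose an irreducible component that
meets $J$, and let $\theta$ be its highest root.
Let $\xi$ be the projection of $\theta$ to $E_A$; it is nonzero.
Since $\theta$ pairs nonnegatively with $I$, and an inverse Cartan matrix has
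nonnegative entries, we have
\[
\xi=\theta-\sum_{\alpha\in I}m_\alpha\alpha
\qquad\text{with all $m_\alpha\ge0$.}
\]
Hence $\pair\xi\beta\ge\pair\theta\beta\ge0$ for all $\beta\in J$.
Some $\pair\xi\beta$ is positive, since $\xi$ is a nonzero vector in the span of
$I\cup J$ and is orthogonal to $I$.
So, for large $t$, the point $p_1=\xi+tp$ lies in $\tau$, and
$J(p_1)\subsetneq J$.
Now $\xi=p_1+t(-p)$ lies in $C$, and has position in $\bar\Phi$.
It is opposed by hypothesis, so $p_1$ is opposed by Lemma \ref{lem:ideal}.

In type $\mathsf C_n$, number the simple roots as
$\alpha_i=e_i-e_{i+1}$ for $i<n$, and $\alpha_n=2e_n$.
Suppose that $J$ lies in a component $\{\alpha_k,\dots,\alpha_n\}$ of $I\cup J$,
as it does when $p=0$.
Then $\theta=2e_k$ is long.
If $\alpha_j$ is the first element of $J$, then $\xi$ is a positive multiple of
$e_k+\dots+e_j$.
So $J(p_1)=J\smallsetminus\{\alpha_j\}$, which lies in
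$\{\alpha_{j+1},\dots,\alpha_n\}$.
By induction, only long roots occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centre}]
\emph{Reduction to the irreducible case.}
Write $V=V_0\times V_1\times\dots\times V_m$, where $V_0$ is the space of
$W$-fixed vectors, and the other factors are irreducible.
Correspondingly, $\tau=V_0\times\tau_1\times\dots\times\tau_m$.
Put $C_i=C\cap V_i$.
Then $C_i$ contains $\tau_i$, and $C$ contains
$V_0\times C_1\times\dots\times C_m$, so $\dim C_i=\dim\tau_i$.
If every $C_i$ is completely reducible, then every point of $\tau$ is opposed,
and Corollary \ref{cor:criterion} applies.
Suppose instead that some $C_i$ has a centre $z$.
The stabilizer of $C$ permutes the irreducible factors, and the orbit of $z$ has
at most one point in each of them.
The sum of this orbit is a centre of $C$.

It therefore suffices to treat irreducible $V$.
Suppose that $C$ has no centre; we must show that it is completely reducible.
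By Proposition \ref{prop:BL}, we may assume that $r\ge4$.
Since $\mathsf H_4$ is excluded, $W$ is then the Weyl group of a root system
$\Phi$.
In each case below, we verify the hypothesis of Proposition \ref{prop:cascade}.

\emph{The case $r=\dim\A$.}
Here $\bar\Phi=\Phi$, and the hypothesis holds by Theorem \ref{thm:root}(2).

In the remaining cases, the rank is at least $5$.

\emph{Types $\mathsf A_n$ and $\mathsf E_n$.}
In type $\mathsf A_n$, put $R_1=\bar\Phi$, which is rigid by Lemma \ref{lem:A}.
In type $\mathsf E_n$, use the partition of Proposition \ref{prop:E}.
Let $\U_i$ be the set of unopposed points of $C$ with position in $R_i$.
Automorphisms preserve lengths and root vectors, so $\U_i$ is preserved by the
stabilizer of $C$.
Suppose that some $\U_i$ is nonempty, and take the least such $i$.
Let $\xi,\eta\in\U_i$ satisfy $\pair\xi\eta<0$.
By Lemma \ref{lem:ideal}, $\xi+\eta$ is unopposed, and in particular nonzero.
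Computing in a full apartment that contains $\xi$ and $\eta$, we see from
Lemma \ref{lem:Kostant} and Proposition \ref{prop:E}(b) that $\xi+\eta\in\U_j$
for some $j\le i$.
By minimality, $j=i$.
Now Corollary \ref{cor:Engel} produces a centre, which is a contradiction.

\emph{Types $\mathsf B_n$, $\mathsf C_n$, and $\mathsf D_n$.}
In type $\mathsf D_n$, adding the coordinate hyperplanes as walls turns $V$ into
a non-thick building of type $\mathsf C_n$.
Since $n\ge5$, all automorphisms preserve the subdivision, and $\tau$ contains an
$r$-dimensional facet of it.
So in all three types we may take $\Phi$ to be of type $\mathsf C_n$.
Let $R$ be the set of nonzero projections to $E$ of the long roots $\pm2e_i$.
The space $E$ is defined by equations of the form $x_i=\pm x_j$ and $x_i=0$, so
any two elements of $R$ are equal, opposite, or orthogonal.
Thus $R$ is rigid, and no two unopposed points of $C$ with positions in $R$ make
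an obtuse angle.
The set of these points is preserved by the stabilizer of $C$.
By Corollary \ref{cor:Engel}, it is empty.
\end{proof}

\section{Proof of Theorem \ref{thm:radius}}
\label{sec:radius}

In this section, $\Phi$ is simply laced, and $C$ is a union of chambers.
A chamber whose interior meets $C$ is then contained in $C$.
Call a panel \emph{free} if it lies in exactly one chamber of $C$.

Let $p$ be a free panel, lying in the chamber $c\subset C$.
Choose an apartment $A\supset c$, and let $\alpha$ be the root that vanishes on
$p$ and is positive on the interior of $c$.
Put
\[
\lambda_p(x)=\pair\alpha{\rho_{A,c}x}.
\]
This does not depend on $A$.
It is nonnegative on $C$: if $x\in C\cap A$ and $\pair\alpha x<0$, then convexity
puts the chamber of $A$ across $p$ into $C$.

\begin{lem}
\label{lem:maximal}
Any two chambers of $C$ lie in an apartment $A$ such that every panel in the
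boundary of $C\cap A$ in $A$ is free.
In particular, $C\cap A$ is defined in $A$ by inequalities of the form
$\lambda_p\ge0$, each $\lambda_p$ restricting to a root on $A$.
\end{lem}

\begin{proof}
Among the apartments containing the two chambers, choose one with the most
chambers in $C$.
Suppose that a boundary panel of $C\cap A$ lies in a second chamber $c'$ of $C$.
Its wall bounds a half-apartment containing $C\cap A$.
An apartment that contains this half-apartment and $c'$ has more chambers in $C$
than $A$ does.
\end{proof}

If there are no free panels, then $C$ contains an apartment, and is completely
reducible by Corollary \ref{cor:criterion}.
So we assume that there are some, and define
\[
D(x)=\min_{p\text{ free}}\lambda_p(x)\qquad(x\in C).
\]
On each chamber of $C$, this is the minimum of finitely many roots.
It is Lipschitz, positively homogeneous, nonnegative, positive on the interiors
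of chambers, and invariant under the stabilizer of $C$.

\begin{prop}
\label{prop:concave}
The function $D$ is concave.
\end{prop}

\begin{proof}
By continuity, it is enough to consider segments that join interior points of
chambers and avoid the facets of codimension $2$.
Since $D$ is concave on each chamber, we need only look at a point $x$ where such
a segment crosses a panel $q$, from a chamber $c_1\subset C$ to a chamber
$c_2\subset C$.
It suffices to find a free panel $p$ such that $\lambda_p(x)=D(x)$ and
$\lambda_p$ is concave along the segment near $x$.

Start with any free panel $p\subset c$ such that $\lambda_p(x)=D(x)$.
Choose $A\supset c\cup q$ as in Lemma \ref{lem:maximal}, and let $\alpha$ be the
root that gives $\lambda_p$ on $A$.
Let $\beta$ be the root that vanishes on $q$ and is positive on the interior of
$c$.
Let $c_0$ be the chamber of $A$ containing $q$ on which $\beta\ge0$.
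For each chamber containing $q$, consider the slope of $\lambda_p$ along the
inward normal to $q$ of length $\sqrt2$.
It is $\pair\alpha\beta$ for $c_0$, and $-\pair\alpha\beta$ for every other
chamber.
Thus $p$ has the required property if $\pair\alpha\beta\ge0$, or if
$c_0\in\{c_1,c_2\}$.
Since $\beta\ne-\alpha$, we may assume that
\[
\pair\alpha\beta=-1\quad\text{and}\quad c_0\notin\{c_1,c_2\}.
\]

The vector $u=(2\alpha+\beta)/3$ satisfies $\pair\alpha u=1$ and
$\pair\beta u=0$.
For every root $\gamma$ other than $\alpha$ and $\alpha+\beta$, we have
\[
\pair\gamma u=\tfrac13\bigl(\pair\gamma\alpha+\pair\gamma{\alpha+\beta}\bigr)
\le\tfrac23.
\]
Put $y=x-D(x)u\in A$, noting that $D(x)>0$.
Then $\alpha$ and $\beta$ vanish at $y$.
Each root that defines $C\cap A$ is at least $D(x)$ at $x$.
So each of them, other than $\alpha$ and $\alpha+\beta$, is positive at $y$.
After moving $y$ slightly within $\{\alpha=\beta=0\}$, we may assume that the only
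roots vanishing at $y$ are those of the $\mathsf A_2$ system spanned by $\alpha$
and $\beta$.
Then $C$ contains the chamber $e_0$ of $A$ through $y$ on which $\alpha$ and
$\beta$ are nonnegative.
By the choice of $A$, its panel $p_0$ in the wall of $\alpha$ is free.

For $i\in\{1,2\}$, let $A_i$ be an apartment containing $c_i$ and the
half-apartment $\{\beta\ge0\}$ of $A$.
Identify $A_i$ with $A$ so as to fix this half-apartment.
Let $e_i$ be the chamber of $A_i$ adjacent to $e_0$ across the wall of $\beta$.
A segment from an interior point of the panel $e_0\cap e_i$ to an interior point
of $c_i$ enters the interior of $e_i$, so $e_i\subset C$.
Also $e_1\ne e_2$, because the proper convex subset $A_1\cap A_2$ of $A_1$
contains, and hence equals, the half-apartment.
Let $p_i$ be the other panel of $e_i$ through $y$.
It lies in the wall of $\alpha+\beta$ in $A_i$.

We claim that $p_1$ or $p_2$ is free.
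Otherwise, each $p_i$ lies in another chamber $f_i\subset C$.
Then $f_1,e_1,e_2,f_2$ is a gallery of reduced type in the residue of $y$, which
has type $\mathsf A_2$.
So $f_1$ and $f_2$ are opposite in this residue, and $C$ contains an apartment of
the residue.
One of its six chambers is opposite to $e_0$ in the residue, and $\lambda_{p_0}$
is negative on the interior of that chamber.
This contradiction proves the claim.

Say that $p_1$ is free.
On $A_1$, the function $\lambda_{p_1}$ is the root $\alpha+\beta$.
So $\lambda_{p_1}(x)=D(x)$, and the inward normal slope of $\lambda_{p_1}$ at $q$
is $-1$ in $c_1$.
As above, the slope in $c_2$ is then $\pm1$.
The sum of these two slopes is at most $0$, so $p_1$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:radius}]
If $C$ is not completely reducible, then $D$ is defined, and is superadditive by
Proposition \ref{prop:concave}.
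Lemma \ref{lem:optimal}(c) gives a centre $z$ such that
$\pair zx\ge|z|^2D(x)\ge0$ for all $x\in C$.
\end{proof}

\end{document}
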